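\documentclass[11pt]{amsart}

\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsmath,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\newcommand\sA{{\mathcal A}}
\newcommand\sE{{\mathcal E}}
\newcommand\sF{{\mathcal F}}
\newcommand\sG{{\mathcal G}}
\newcommand\sH{{\mathcal H}}
\newcommand\sI{{\mathcal I}}
\newcommand\sJ{{\mathcal J}}
\newcommand\sK{{\mathcal K}}
\newcommand\sL{{\mathcal L}}
\newcommand\sM{{\mathcal M}}
\newcommand\sN{{\mathcal N}}
\newcommand\sO{{\mathcal O}}
\newcommand\sQ{{\mathcal Q}}
\newcommand\sT{{\mathcal T}}
\newcommand\sU{{\mathcal U}}
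\newcommand\rp{{\mathbf P}}
\newcommand\bq{{\mathbf Q}}
\newcommand\bc{{\mathbf C}}
\newcommand\rl{{\mathbf L}}
\newcommand\rr{{\mathbf R}}
\newcommand\lot{\otimes^{\mathbf L}}
\newcommand{\pic}[1]{{\rm Pic}^0(#1)}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Sym}{Sym}

\subjclass[2020]{14K12, 14F17, 14C20, 13D02}

\title[Theta-regularity and Seshadri constants]
{Theta-regularity of smooth subvarieties and Seshadri constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth subvariety of dimension $n$ and degree $d$ of a polarized complex abelian variety has $\Theta$-regularity at most $d/n!+c\sqrt d$, where $c$ depends only on the dimension of the abelian variety. The coefficient $1/n!$ is optimal, and no linear bound holds for singular subvarieties. This gives an asymptotically sharp answer, for smooth subvarieties, to the Eisenbud--Goto type problem posed by Lombardi and Niu. The main step holds in any ambient variety: the Castelnuovo--Mumford regularity of a smooth subvariety differs from the reciprocal of its Seshadri constant by $O(\sqrt d)$, and this order of error is optimal. We then bound the Seshadri constant in the abelian case by reduction to positive characteristic.
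\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\rp^r$ be a non-degenerate complex variety of dimension $n$, codimension $e$ and degree $d$. Eisenbud and Goto \cite{EG} conjectured that its Castelnuovo--Mumford regularity satisfies $\reg(X)\leq d-e+1$. This holds for curves \cite{GLP} and smooth surfaces \cite{Laz1}, and up to a small constant for smooth varieties of low dimension (see for instance \cite{Kw}). It fails badly for singular varieties \cite{MP}, \cite{Ch}. For smooth varieties of arbitrary dimension, the bounds of Mumford \cite{BM}, Bertram--Ein--Lazarsfeld \cite{BEL} and Kwak--Park \cite{KP} are linear in $d$, with a coefficient that grows with $n$ or $e$.

This paper concerns the corresponding question for an $n$-dimensional subvariety $X$ of a polarized abelian variety $(A,\Theta)$, of degree $d=(\Theta^n\cdot X)$. Extending the notation of Lombardi--Niu \cite{LN}, we ask for which integers $m$ the following hold:
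\begin{itemize}
\item[$(AA_m)$] $H^i\big(X,\sO_X(m\Theta)\otimes\alpha\big)=0$ for all $i>0$ and $\alpha\in\pic A$;
\item[$(AB_m)$] every section of $\sO_X(m\Theta)\otimes\alpha$ extends to $A$, for all $\alpha\in\pic A$;
\item[$(AC_m)$] the sheaf $\sI_X(m\Theta)$ is globally generated.
\end{itemize}
All three hold once $m$ is at least the $\Theta$-\emph{regularity} $\reg_\Theta(X)$ of Pareschi--Popa \cite{PP} (see Definition \ref{def-reg}). Lombardi and Niu proved that an integral curve satisfies $\reg_\Theta(X)\leq 4d+2\dim A+1$. At the end of their introduction they ask for a bound in higher dimension, as a counterpart of the Eisenbud--Goto conjecture. For smooth $X$, a first linear bound, roughly $(n+1)3^{n+1}d$, comes from applying Mumford's theorem to the embedding given by $|3\Theta|$. Our main result determines the true rate of growth.

\begin{theorem}\label{thm-main}
For every $r$ there is a constant $c(r)$ with the following property. If $(A,\Theta)$ is a polarized complex abelian variety of dimension $r$ and $X\subsetneq A$ is a smooth subvariety of dimension $n$ and degree $d$, then
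$$\reg_\Theta(X)\;\leq\;\frac{d}{n!}+c(r)\sqrt d.$$
\end{theorem}

\begin{cor}\label{cor-prop}
In the situation of Theorem \ref{thm-main}, properties $(AA_m)$, $(AB_m)$ and $(AC_m)$ hold for all $m\geq d/n!+c(r)\sqrt d$.
\end{cor}

The coefficient $1/n!$ cannot be lowered for any $1\leq n<r$ (Example \ref{ex-sharp}). Smoothness cannot be dropped. Indeed, for $3\leq n\leq r-2$, examples of Choe \cite{Ch} lead to integral subvarieties of any $(A,\Theta)$ whose $\Theta$-regularity grows at least like $d^{\lfloor (n+1)/2\rfloor}$ (Proposition \ref{prop-sing}).

Theorem \ref{thm-main} combines two results about the $s$-\emph{invariant} studied by Cutkosky--Ein--Lazarsfeld \cite{CEL}. For a subvariety $X$ of a polarized variety $(M,H)$, this is the reciprocal of the Seshadri constant of $H$ along $X$:
$$s_H(X)\;:=\;\min\{s\geq0\mid sH-E\text{ is nef on }{\rm Bl}_XM\},$$
where $E$ is the exceptional divisor. It measures how highly secant to $X$ a curve can be, relative to its degree. By \cite{CEL} it equals $\lim_k\reg(\sI_X^k)/k$. We show that for smooth $X$ it nearly determines the regularity of $\sI_X$ itself.

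\begin{theorem}\label{thm-s}
For every $r$ there is a constant $c'(r)$ such that every smooth complex subvariety $X\subsetneq\rp^r$ of degree $d$ satisfies
$$s(X)\;\leq\;\reg(X)\;\leq\; s(X)+c'(r)\sqrt d.$$
The same inequalities hold for smooth subvarieties of any smooth projective variety $M$ with a very ample divisor $H$, with a constant depending on $(M,H)$. They also hold for $s_\Theta$ and $\reg_\Theta$ on a polarized abelian variety, with a constant depending on $\dim A$ and $h^0(A,\sO_A(\Theta))$.
\end{theorem}

The exponent $1/2$ is optimal, as complete intersections of codimension two show (Example \ref{ex-ci}). Gruson--Lazarsfeld--Peskine \cite{GLP} found that, with few exceptions, a curve of extremal regularity has an extremal secant line. Theorem \ref{thm-s} extends this principle to smooth varieties of every dimension: any regularity much larger than $\sqrt d$ is accounted for by a single curve in the blow-up. Since $s(X)\leq d$ in projective space, the theorem also contains the Eisenbud--Goto bound for smooth varieties up to $O(\sqrt d)$.

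The inequality $s(X)\leq d$ in $\rp^r$ is proved with cones over $X$, and on an abelian variety a different argument is needed. Let $\beta(\Theta)\leq1$ be the basepoint-freeness threshold of Jiang--Pareschi \cite{JP}.

\begin{theorem}\label{thm-sesh}
A smooth subvariety $X\subsetneq A$ of dimension $n$ and degree $d$ of a polarized complex abelian variety satisfies
$$s_\Theta(X)\;\leq\;\beta(\Theta)^{n+1}\,\frac{d}{n!}\;\leq\;\frac d{n!}.$$
\end{theorem}

This leads to two bounds with no error term.

\begin{cor}\label{cor-exact}
Let $X$ be as in Theorem \ref{thm-sesh}, of codimension $e$.
\begin{itemize}
\item[(i).] For $k\geq1$ and $t>(k+e-1)\,d/n!$, the sheaf $\sI_X^k(t\Theta)$ satisfies $I.T.0$.
\item[(ii).] If $\Theta$ is globally generated and $d$ is large enough in terms of $(A,\Theta)$, then $\reg_\Theta(X)\leq d/n!$.
\end{itemize}
\end{cor}

We now outline the proof of Theorem \ref{thm-s}. In \S\ref{sec-crit} we give a vanishing criterion in the style of Nakai's criterion for ampleness. Roughly, it suffices to show that on each subvariety $Y\subset\rp^r$ the higher cohomology of the derived restriction of $\sI_X(t)$, for $t\geq s(X)$, is killed by a generically surjective map of degree $O(\sqrt d)$. We check this in \S\ref{sec-proj}. If $Y\not\subset X$, the obstruction is an excess normal bundle. We trivialize it away from a hypersurface of degree $O(\sqrt d)$ by differentiating a form that is very singular along a cone over $X$. If $Y\subset X$, the obstruction is the normal bundle, whose second Chern class is only linear in $d$. Bogomolov's inequality reduces us to bundles for which $c_1^2$ is also $O(d)$, and these behave like bundles on a curve. For Theorem \ref{thm-sesh}, we count sections on the product of $X$ with a curve in characteristic $p$.

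Several ingredients are adapted from other settings. The use of duality in Lemma \ref{lem-form} is close to Chardin--Philippon \cite{ChP}. The differentiation in Lemma \ref{lem-dyn} follows the dynamic interpretation of excess intersections \cite[Chapter 11]{Fu}. The divisors in Lemma \ref{lem-basis} are the basis type divisors of Fujita--Odaka \cite{FO}, used in families over curves by Codogni--Patakfalvi \cite{CoP}. The argument of \S\ref{sec-sesh} is in the spirit of Frobenius amplitude \cite{Ar} and Frobenius--Seshadri constants \cite{MS}.

\begin{problem}
The error term is necessary in Theorem \ref{thm-s}, but we do not know whether it is necessary in Theorem \ref{thm-main}. Is every smooth subvariety of a polarized abelian variety $(d/n!+2)$-$\Theta$-regular?
\end{problem}

\subsection*{Notation}
Varieties are reduced and irreducible. They are defined over $\bc$, except in part of \S\ref{sec-sesh}. We often omit pull-backs of divisors and bundles from the notation, and we write $\equiv$ for numerical equivalence. Projective bundles parametrize one-dimensional quotients. For multiplier ideals $\sJ(\cdot)$ and twisted bundles $\sE\langle\cdot\rangle$ we follow \cite{Laz2}.

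\section{Preliminaries: regularity, $s$-invariants and adjoint sheaves}\label{sec-prelim}

\begin{defn}[\cite{PP}, \cite{JP}]\label{def-reg}
Let $\sF$ be a coherent sheaf on a polarized abelian variety $(A,\Theta)$, and put $V^i(\sF)=\{\alpha\in\pic A\mid H^i(A,\sF\otimes\alpha)\neq0\}$.
\begin{itemize}
\item[(i).] $\sF$ satisfies $I.T.0$ if $V^i(\sF)$ is empty for all $i>0$. It is $M$-\emph{regular} if $V^i(\sF)$ has codimension greater than $i$ for all $i>0$.
\item[(ii).] A subvariety $X$ is $m$-$\Theta$-\emph{regular} if $\sI_X((m-1)\Theta)$ is $M$-regular. The least such $m\geq1$ is $\reg_\Theta(X)$.
\item[(iii).] For $t=a/b\in\bq$, we say that $\sF\langle t\Theta\rangle$ satisfies $I.T.0$ if $(b_A^*\sF)(ab\Theta)$ does, where $b_A$ is multiplication by $b$. The threshold $\beta(\Theta)$ is the infimum of the $t$ for which $\sI_0\langle t\Theta\rangle$ satisfies $I.T.0$, where $\sI_0$ is the ideal of the origin.
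\end{itemize}
\end{defn}

\begin{theorem}\label{thm-known}
Let $\sF$ be a coherent sheaf on $(A,\Theta)$.
\begin{itemize}
\item[(i).] If $\sF$ is $M$-regular, then it is a quotient of a direct sum of elements of $\pic A$. Moreover, for $m\geq1$ the sheaf $\sF(m\Theta)$ is globally generated and satisfies $I.T.0$.
\item[(ii).] In any characteristic, the condition $I.T.0$ for $\sF\langle t\Theta\rangle$ is independent of the fraction representing $t$. It is preserved by increasing $t$ and by pulling back under isogenies.
\item[(iii).] One has $\beta(\Theta)\leq1$, with strict inequality exactly when $\Theta$ is globally generated.
\end{itemize}
\end{theorem}
\begin{proof}
Part (i) is \cite[Propositions 2.9, 2.12 and 2.13]{PP}. For (ii) see \cite[\S3]{Ca}; the statement on isogenies holds because the push-forward of the structure sheaf under an isogeny is an iterated extension of elements of $\pic A$. For (iii) see \cite[\S8]{JP}.
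\end{proof}

If $X\subsetneq M$ are both smooth, then ${\rm Bl}_XM=\rp(\sI_X)$. Hence $s_H(X)$ is the least $s\geq0$ such that
\begin{equation}\label{eq-curves}
\deg\sM\;\geq\;-s\deg g^*H
\end{equation}
for every morphism $g:C\to M$ from a smooth projective curve and every invertible quotient $\sM$ of $g^*\sI_X$. Suppose that $H$ embeds $M$ in $\rp^N$. An invertible quotient of $g^*\sI_{X/\rp^N}$ either receives a non-zero map from $g^*\sI_{M/\rp^N}$ or is a quotient of $g^*\sI_{X/M}$. Therefore
\begin{equation}\label{eq-max}
s(X\subset\rp^N)\;\leq\;\max\{s_H(X),\,s(M\subset\rp^N)\}.
\end{equation}

We will test cohomology against the following sheaves.

\begin{defn}
An \emph{adjoint sheaf} on a projective variety $W$ is a sheaf of the form
$$\sG=\mu_*\big(\omega_F\otimes\Lambda\otimes\sJ(\Xi)\big).$$
Here $\mu:F\to W$ is a morphism from a smooth projective variety, $\Lambda$ is a line bundle, and $\Xi$ is an effective $\bq$-divisor with $\Lambda-\Xi$ ample. We call $\sG$ \emph{dominant} if $\mu$ is surjective.
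\end{defn}

\begin{lemma}\label{lem-adj}
Let $\sG$ be an adjoint sheaf on $W$.
\begin{itemize}
\item[(i).] $\sG$ has no higher cohomology. Its twists by nef line bundles are adjoint. Its direct image under any morphism of projective varieties is adjoint, and the higher direct images vanish.
\item[(ii).] In the definition of $\sG$ one may replace $F$ by any smooth projective birational model dominating it. In particular one may assume that $\Xi$ has simple normal crossing support and $\lfloor\Xi\rfloor=0$.
\item[(iii).] If $\sG$ is dominant and $\Gamma$ is a big line bundle on $W$, then $\sG\otimes\Gamma$ contains a dominant adjoint sheaf that equals it on a dense open set.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) follows from Nadel vanishing and \cite[Lemma 4.3.10]{Laz2}. For (ii), pull back $\Lambda$ and $\Xi$, and add to $\Xi$ a small multiple of an effective exceptional divisor whose negative is relatively ample. By \cite[Theorem 9.2.33]{Laz2} this does not change $\sG$. On a log resolution, subtract $\lfloor\Xi\rfloor$ from both $\Lambda$ and $\Xi$. For (iii), choose an effective $\bq$-divisor $\Delta\equiv\Gamma$ and replace $(\Lambda,\Xi)$ by $(\Lambda+\mu^*\Gamma,\,\Xi+\mu^*\Delta)$.
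\end{proof}

\section{A vanishing criterion}\label{sec-crit}

In this section and the next, $X\subsetneq\rp^r$ is a smooth subvariety of dimension $n$, codimension $e$ and degree $d$. We put $s=s(X)$ and write $H$ for the hyperplane class. The notation $a\lesssim b$ means that $a\leq cb$ for a constant $c$ depending only on $r$. A \emph{model} of a subvariety $Y\subset\rp^r$ is a birational morphism $\nu:W\to Y$ with $W$ smooth and projective. On a model, $H$ is globally generated and big.

\begin{defn}\label{def-negl}
Let $W$ be a model and let $j\geq0$ be an integer.
\begin{itemize}
\item[(i).] A $\bq$-divisor class $\Gamma$ on $W$ is $j$-\emph{small} if $jH+\Gamma$ and $jH-\Gamma$ are big.
\item[(ii).] A complex $\sQ\in\mathbf D^b(W)$ is $j$-\emph{negligible} if the following holds. For every dominant adjoint sheaf $\sG$ on $W$, there are a dominant adjoint sheaf $\sG'$ and a generically surjective map $\sG'\to\sG(j)$ such that
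$$H^i(W,\sG'\lot\sQ\otimes\sA)\longrightarrow H^i(W,\sG(j)\lot\sQ\otimes\sA)$$
is zero for all $i>0$ and all line bundles $\sA$ with $\sA-sH$ nef. We say that such a map \emph{kills} $\sQ$.
\end{itemize}
\end{defn}

\begin{lemma}\label{lem-rules}
The following rules hold on any model $W$.
\begin{itemize}
\item[(i).] A line bundle $\sM$ with $\sM+sH$ nef is $0$-negligible.
\item[(ii).] If $\sQ$ is $j$-negligible, so are $\sQ[1]$ and the twists of $\sQ$ by nef line bundles. If $\Gamma$ is a $j'$-small line bundle, then $\sQ\otimes\Gamma$ is $(j+2j')$-negligible.
\item[(iii).] If $\sQ'\to\sQ\to\sQ''$ is an exact triangle, with $\sQ'$ $j'$-negligible and $\sQ''$ $j''$-negligible, then $\sQ$ is $(j'+j'')$-negligible.
\item[(iv).] Let $Z$ be a $j'$-small effective divisor, and let $\psi:\sE\to\sE'$ be a map of sheaves whose kernel and cokernel are annihilated by $\sO_W(-Z)$. If one of $\sE[i]$, $\sE'[i]$ is $j$-negligible, then the other is $(j+6j')$-negligible.
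\item[(v).] If the derived pull-back of $\sQ$ to a higher model is $j$-negligible, then so is $\sQ$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) is Lemma \ref{lem-adj}(i), and the first assertion of (ii) is clear. For the second, use Lemma \ref{lem-adj}(iii) to choose in turn an inclusion $\sG_1\subset\sG(j'H+\Gamma)$, a map $\sG_2\to\sG_1(j)$ killing $\sQ$, and an inclusion $\sG_3\subset\sG_2(j'H-\Gamma)$. The composite $\sG_3\to\sG(j+2j')$ kills $\sQ\otimes\Gamma$.

For (iii), choose $\sG_1\to\sG(j')$ killing $\sQ'$ and $\sG_2\to\sG_1(j'')$ killing $\sQ''$. The second map sends any cohomology class of $\sQ$ to a class coming from $\sQ'$, and the first map sends that class to zero.

In (iv), multiplication by the equation of $Z$ induces maps $\sE'(-Z)\to{\rm Im}\,\psi$ and $({\rm Im}\,\psi)(-Z)\to\sE$. They give a map $\sE'(-2Z)\to\sE$ whose composites with $\psi$ are the natural maps. Now suppose that the natural map $\sQ(-2Z)\to\sQ$ factors through a $j$-negligible complex $\sQ'$. Choose $\sG_1\to\sG(j)$ killing $\sQ'$, and $\sG_2\subset\sG_1(2j'H-2Z)$. Then $\sG_2\to\sG(j+2j')$ kills $\sQ$. Apply this to $\sE'(-2Z)\to\sE\to\sE'$ and, using (ii), to $\sE(-2Z)\to\sE'(-2Z)\to\sE$.

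Part (v) follows from Lemma \ref{lem-adj}(i),(ii) and the projection formula.
\end{proof}

For the rest of the section we fix $j\geq1$ and assume:
\begin{equation}\tag{$*_j$}\label{eq-star}
\text{every subvariety $Y\subset\rp^r$ has a model $\nu$ on which $\rl\nu^*\sI_X$ is $j$-negligible.}
\end{equation}
Our first task is to replace the maps of Definition \ref{def-negl} by homogeneous polynomials.

\begin{lemma}\label{lem-form}
There is an integer $c_1=c_1(r)\geq 1$ with the following property. Let $a\geq j$, and let $Y$ be an irreducible component of the zero locus of a (possibly empty) set of forms of degree $a$. Then there is a form $f$ of degree at most $c_1a$, not vanishing on $Y$, such that multiplication by $f$ is zero on $H^i\big(\sO_Y\lot\sI_X(t)\big)$ for all $i>0$ and $t\geq s$.
\end{lemma}
\begin{proof}
Let $h$ be the codimension of $Y$. We first find $h$ forms of degree $ha$ that generate $\sI_Y$ at the generic point of $Y$. Assume $h>0$. Let $\mathfrak a$ be the ideal sheaf generated by the given forms, and let $\lambda\leq h$ be its log canonical threshold at the generic point of $Y$. At that point $\sJ(\mathfrak a^\lambda)$ is non-trivial and reduced, so it equals $\sI_Y$. By Nadel vanishing $\sJ(\mathfrak a^\lambda)$ is $ha$-regular, and this provides the forms.

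Let $K\to\sO_Y$ be their Koszul complex, and let $\nu:W\to Y$ be a model as in \eqref{eq-star}. Put $b=h^2a-r-1$. The trace map and the self-duality of $K$ give
$$\tau:\ \nu_*\omega_W\longrightarrow\rr\mathcal Hom(\sO_Y,\omega_{\rp^r})[h]\longrightarrow K^\vee\otimes\omega_{\rp^r}[h]\simeq K(b)\longrightarrow\sO_Y(b).$$
This composite is an isomorphism at the generic point of $Y$. For $m\geq1$ the map $H^0(\sO_{\rp^r}(b+m))\to H^0(K(b+m))$ is surjective, because $H^i(K^{-i}(b+m))=0$ for $i>0$. Hence $\tau$ sends sections of $\omega_W(m)$ to restrictions of forms.

Since $H$ is nef and big on $W$, the sheaf $\omega_W(1)$ is dominant adjoint. Choose $\sG'\to\omega_W(j+1)$ killing $\rl\nu^*\sI_X$. By Lemma \ref{lem-adj}(i) the sheaf $\nu_*\sG'$ is $r$-regular, so $\nu_*\sG'(r)$ is globally generated. It therefore has a section for which the composite
$$\sO_Y\longrightarrow\nu_*\sG'(r)\longrightarrow\nu_*\omega_W(j+r+1)\stackrel{\tau}{\longrightarrow}\sO_Y(b+j+r+1)$$
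is non-zero. This composite is multiplication by a form $f$. After tensoring with $\sI_X(t)$, the middle arrow is zero on higher cohomology, by the projection formula.
\end{proof}

The next lemma applies to arbitrary subvarieties, whatever the degrees of their equations.

\begin{lemma}\label{lem-kill}
Let $Z\subset\rp^r$ be a subvariety and let $\sG$ be an $r$-regular coherent $\sO_Z$-module. There is a form of degree $\lesssim j$, not vanishing on $Z$, which annihilates $H^i\big(\sG\lot\sI_X(t)\big)$ for all $i>0$ and $t\geq s+2r$.
\end{lemma}
\begin{proof}
Let $Z_a$ be the zero locus of all forms of degree $a$ vanishing on $Z$. Let $\delta(a)$ be the largest dimension of a component of $Z_a$ containing $Z$. The function $\delta$ is non-increasing with values in $[0,r]$. So $\delta(a)=\delta(c_1a)$ for some $a=c_1^ij$ with $0\leq i\leq r$. Choose a component $Y\supset Z$ of $Z_{c_1a}$ of this dimension. It is also a component of $Z_a$, so Lemma \ref{lem-form} gives a form $f$ of degree at most $c_1a$ not vanishing on $Y$. Since $Y\subset Z_{c_1a}$, this form does not vanish on $Z$.

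The sheaf $\sG$ has a resolution whose $p$-th term is a sum of copies of $\sO_{\rp^r}(-r-p)$ (\cite[Proposition 1.8.8]{Laz2}). For $i>0$ this gives a filtration of $H^i\big(\sG\lot\sO_Y\lot\sI_X(t)\big)$, compatible with multiplication by forms. Its graded pieces are subquotients of sums of the groups
$$H^{i+p}\big(\sO_Y\lot\sI_X(t-r-p)\big),\qquad 0\leq p\leq r-1.$$
Each piece is annihilated by $f$, so the whole group is annihilated by $f^r$. Finally, $\sG$ is an $\sO_Y$-module, so the composite $\sG\to\sG\lot\sO_Y\to\sG$ is the identity. Hence $f^r$ is the required form.
\end{proof}

\begin{prop}\label{prop-crit}
If \eqref{eq-star} holds, then $\reg(X)-s\lesssim j$.
\end{prop}
\begin{proof}
Multiplying by linear forms, we may assume that all the forms of Lemma \ref{lem-kill} have the same degree $b\lesssim j$. Let $\sG$ be an adjoint sheaf on $\rp^r$, defined by $(F,\mu,\Lambda,\Xi)$. We prove by induction on $\dim F$ that
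\begin{equation}\label{eq-ind}
H^i\big(\sG\lot\sI_X(t)\big)=0\quad\text{for }i>0\text{ and }t\geq s+2r+b\dim F.
\end{equation}
The proposition follows by taking $F=\rp^r$, $\Lambda=\sO(r+1)$ and $\Xi=0$. If $\dim F=0$ there is nothing to prove.

Apply Lemma \ref{lem-kill} with $Z=\mu(F)$. Let $f$ be the resulting form and let $\Gamma$ be the divisor of $\mu^*f$. The group in \eqref{eq-ind} injects into $H^i\big((\sG(b)/f\sG)\lot\sI_X(t-b)\big)$. It is therefore enough to filter $\sG(b)/f\sG$ by adjoint sheaves coming from varieties of dimension $\dim F-1$.

By Lemma \ref{lem-adj}(ii) we may assume that $\Xi+\Gamma$ has simple normal crossing support and $\lfloor\Xi\rfloor=0$. After slightly increasing the coefficients of $\Xi$ along $\Gamma$, we may also assume that $\lfloor\Xi+u\Gamma\rfloor$ grows by one prime divisor at a time as $u$ goes from $0$ to $1$. Put
$$\Lambda_u=\Lambda+\Gamma-\lfloor\Xi+u\Gamma\rfloor\;\equiv\;(\Lambda-\Xi)+(1-u)\Gamma+\{\Xi+u\Gamma\}.$$
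Since $\Gamma$ is nef, the sheaves $\mu_*(\omega_F\otimes\Lambda_u)$ are adjoint, and the higher direct images vanish. These sheaves decrease from $\sG(b)$ to $f\sG$. Suppose that the round-down grows by $F_1$ at $u$. The corresponding quotient is $\mu_*(\omega_{F_1}\otimes\Lambda_u|_{F_1})$. It is adjoint, because $F_1$ does not occur in $\{\Xi+u\Gamma\}$.
\end{proof}

\section{Regularity of smooth subvarieties of projective space}\label{sec-proj}

We now verify \eqref{eq-star} with $j\lesssim\sqrt d$. Theorem \ref{thm-s} is clear for hypersurfaces in $\rp^r$, so we assume $e\geq2$. In this section \emph{negligible} and \emph{small} mean $j$-negligible and $j$-small for some $j\lesssim\sqrt d$. The number of times we apply Lemma \ref{lem-rules} will be bounded in terms of $r$. No constant depends on the subvariety $Y$.

We regard $\rp^r$ as the space of lines in $V=\bc^{r+1}$ and put
$$N=N_{X/\rp^r}(-1).$$
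This bundle is a quotient of $V\otimes\sO_X$. By the definition of $s$, the twisted bundle $N^\vee\langle sH\rangle$ is nef.

\subsection{Subvarieties not contained in $X$}

Let $Y\not\subset X$, and choose a model $\nu:W\to Y$ on which $\sI_X\cdot\sO_W=\sO_W(-D)$ is invertible. Then $\sO_D(D-H)$ is a subbundle of $N|_D$. Let $\sN$ be the quotient, a bundle of rank $e-1$ on $D$ generated by $V$. General vectors $p_1,\dots,p_{e-1}\in V$ define a map
\begin{equation}\label{eq-triv}
\sO_D^{\oplus(e-1)}\longrightarrow\sN
\end{equation}
whose determinant $z$ is a non-zero-divisor. Its zero scheme $Z$ is either empty or a local complete intersection of codimension two in $W$.

\begin{lemma}\label{lem-dyn}
The vectors $p_i$ can be chosen so that $H^0\big(W,\sI_Z^m(mj)\big)\neq0$ for some $m\geq1$ and some $j\lesssim\sqrt d$.
\end{lemma}
\begin{proof}
First choose $p_1,\dots,p_{e-2}$ general, and let $\Pi\subset V$ be their span. They are independent in $\sN$ outside a subset of codimension two in $D$. Projection from $\Pi$ maps $X$ onto a subvariety $\overline X\subset\rp^{n+2}$ of codimension two and degree at most $d$.

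Let $\partial_1,\partial_2$ be two general constant vector fields on $V/\Pi$. A form $G$ of degree $mj$ has multiplicity at least $m$ along $\overline X$ provided that $\partial_1^a\partial_2^bG$ vanishes on $\overline X$ for all $a+b<m$. For $m\gg0$ this imposes at most
$$(1+o(1))\,\frac{m^2}2\cdot\frac{d\,(mj)^n}{n!}$$
linear conditions, on a space of dimension at least $(mj)^{n+2}/(n+2)!$. So a non-zero $G$ exists once $j^2>\binom{n+2}2d$. We regard $G$ as a form on $V$, and choose $p=p_{e-1}$ general, so that in particular $G(p)\neq0$. On the affine cone over $Y$, expand
$$G(y+tp)=t^{\ell}G_\ell(y)+t^{\ell+1}G_{\ell+1}(y)+\cdots,\qquad G_\ell\neq0.$$
The form $G_\ell$ has degree at most $mj$, so it suffices to prove that it lies in $\sI_Z^m$. This ideal has no embedded components. We may therefore work analytically near a general point $w$ of a component of $Z$. At such a point $p_1,\dots,p_{e-2}$ are independent in $\sN$.

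Lift $\nu$ near $w$ to a map $\widehat\nu$ into $V\setminus0$. Adding $\Pi$ to the germ at $\widehat\nu(w)$ of the affine cone over $X$ gives a smooth germ of codimension two in $V$. Let $f_1,f_2$ be its equations. Then $G\in(f_1,f_2)^m$. The line $\sO_D(D-H)$ is independent of $p_1,\dots,p_{e-2}$ in the fibre of $N$ at $w$. So we may assume that $f_1\circ\widehat\nu$ is a local equation of $D$, and write $f_2\circ\widehat\nu=a\cdot(f_1\circ\widehat\nu)$ for a function $a$. Put $g_i(y,t)=f_i(\widehat\nu(y)+tp)$. Then
$$g_2-ag_1=t\,h(y,t),\qquad h(y,0)=\partial_pf_2-a\,\partial_pf_1.$$
On $D$, the covector $df_2-a\,df_1$ generates the annihilator of $\sO_D(D-H)$ and $p_1,\dots,p_{e-2}$. Hence $h(y,0)$ restricts on $D$ to a unit times $z$.

It follows that $g_1,h,t$ define $Z\times\{0\}$ and form a regular sequence. In particular $t$ is a non-zero-divisor modulo $(g_1,h)^m$. The function $G(\widehat\nu(y)+tp)$ lies in $(g_1,g_2)^m\subset(g_1,h)^m$, so its quotient by $t^\ell$ also lies in $(g_1,h)^m$. Setting $t=0$ gives $G_\ell\in\sI_Z^m$.
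\end{proof}

\begin{prop}\label{prop-out}
If $Y\not\subset X$, then $\rl\nu^*\sI_X$ is negligible on some model of $Y$.
\end{prop}
\begin{proof}
Take $Z$ as in Lemma \ref{lem-dyn}, and pass to a higher model on which its ideal becomes $\sO_W(-Z')$. The effective divisor $Z'$ is small by that lemma. We keep the names $D$ and $\sN$ for their pull-backs.

Locally, the Koszul complex of $X$ pulls back to the Koszul complex of $(f,0,\dots,0)$, where $f$ is an equation of $D$. This gives the excess intersection formula $L_p\nu^*\sO_X\simeq(\bigwedge^p\sN^\vee)(-p)$. Hence $\rl\nu^*\sI_X$ is an iterated extension of
$$\sO_W(-D)\qquad\text{and}\qquad\big(\textstyle\bigwedge^p\sN^\vee\big)(-p)[p-1],\quad1\leq p\leq e-1.$$
We now use Lemma \ref{lem-rules}. The sheaves $\sO_W$ and $\sO_W(-D)$ are negligible by (i), so $\sO_D$ is negligible by (ii) and (iii). The dual of \eqref{eq-triv} maps $\bigwedge^p\sN^\vee$ to a sum of copies of $\sO_D$. The kernel and cokernel of this map are annihilated by $z$ and by the ideal of $D$, hence by $\sO_W(-Z')$. So $\bigwedge^p\sN^\vee$ is negligible by (iv). We conclude by (ii) and (iii).
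\end{proof}

\subsection{Bundles with small $c_1^2$}

Let $W$ be a model of dimension $k\geq1$. If $k\geq2$, put
$$\langle x,y\rangle=\frac{(x\cdot y\cdot H^{k-2})}{(H^k)}.$$
If $k=1$, all hypotheses on this pairing below are to be omitted. By the Hodge index theorem, $\langle x,x\rangle\leq0$ whenever $\langle x,H\rangle=0$. If $B$ is nef and $\langle B,B\rangle\leq j^2$, the Khovanskii--Teissier inequalities \cite[\S1.6]{Laz2} give
\begin{equation}\label{eq-KT}
(B^i\cdot H^{k-i})\leq j^i\,(H^k)\quad\text{for }2\leq i\leq k.
\end{equation}
Note that the hypothesis places no bound on $(B\cdot H^{k-1})$.

\begin{lemma}\label{lem-siu}
Let $B,B'$ be nef $\bq$-classes with $(B\cdot H^{k-1})=(B'\cdot H^{k-1})$ and $\langle B+B',B+B'\rangle\lesssim d$. Then $B-B'$ is small.
\end{lemma}
\begin{proof}
Choose $j\lesssim\sqrt d$ so that \eqref{eq-KT} holds for $B+B'$. Expand $(B+uH)^k-k\,(B+uH)^{k-1}\cdot B'$ in powers of $u$. The coefficient of $u^{k-1}$ vanishes. For $u\geq j$ the expression is therefore at least $(u^k-k2^kj^2u^{k-2})(H^k)$, which is positive for some $u\lesssim\sqrt d$. By Siu's inequality \cite[Theorem 2.2.15]{Laz2}, the class $uH+B-B'$ is big. The roles of $B$ and $B'$ are symmetric.
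\end{proof}

In the rest of this subsection, $\sN$ is a globally generated bundle of rank $w\leq r$ on $W$, and its determinant $B$ satisfies $\langle B,B\rangle\lesssim d$. We put $P=\rp(\sN^\vee)$ and write $\xi$ for the tautological class, so that $-K_{P/W}=w\xi+B$. The bundle $\sN^\vee(B)\simeq\bigwedge^{w-1}\sN$ is globally generated.

\begin{lemma}\label{lem-basis}
There are an integer $u\lesssim\sqrt d$ and an effective $\bq$-divisor $\Delta$ on $P$ such that $-K_{P/W}+uH-\Delta$ is ample and the restriction of $\Delta$ to a general fibre of $P\to W$ is klt.
\end{lemma}
\begin{proof}
It is enough to find an effective $\Delta_0\equiv w\xi+\theta B+u_0H$, log canonical on a general fibre, with $\theta\leq1$ and $0\leq u_0\lesssim\sqrt d$. Indeed, write $H\equiv A_0+E_0$ on $W$, with $A_0$ ample and $E_0$ effective. Take $u=u_0+1$ and $\Delta=(1-\varepsilon)\Delta_0+E_0$. Then $-K_{P/W}+uH-\Delta$ is the sum of $\varepsilon w\xi+A_0$ and a nef class, so it is ample for small $\varepsilon>0$.

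If $B$ is trivial then so is $\sN$, and we take the coordinate hyperplanes for $\Delta_0$. Otherwise fix a smooth non-zero divisor $T\in|B|$. By \eqref{eq-KT} there is a positive integer $v\lesssim\sqrt d$ such that
\begin{equation}\label{eq-upper}
B\cdot(B+vH)^{k-1}\;\leq\; v^{k-1}(B\cdot H^{k-1})+\tfrac1kv^k(H^k).
\end{equation}
For $m\gg0$ and integers $b\leq m$, put
$$V_b=H^0\big(W,\Sym^m\sN^\vee\otimes\sO_W(bB+mvH)\big).$$
Let $\rho_b$ be the rank of the subsheaf generated by $V_b$, and let $R$ be the rank of $\Sym^m\sN^\vee$. Then $\rho_m=R$, and $V_b=0$ for $b\ll0$.

The kernel of the restriction of $V_b$ to $T$ is $V_{b-1}$. Also, $\Sym^m\sN^\vee$ is a subbundle of a trivial bundle. On each component of $T$ the restricted sections generate a sheaf of rank at most $\rho_b$, and a coordinate projection embeds this sheaf in $\rho_b$ copies of $\sO(bB+mvH)$. Summing over $b$, we obtain
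$$\dim V_m\;\leq\;\Big(\sum_{b\leq m}\rho_b\Big)\,h^0\big(T,\sO_T(mB+mvH)\big).$$
On the other hand, $\xi+B$ is nef and $c_1(\sN^\vee(B))=(w-1)B$. Apply asymptotic Riemann--Roch to $\xi+B+vH$ on $P$, and keep only the two terms of highest order in $v$. This gives
$$\dim V_m\;\geq\;(1-o(1))\,\frac{Rm^k}{(k-1)!}\Big(\big(1-\tfrac1w\big)v^{k-1}(B\cdot H^{k-1})+\tfrac1kv^k(H^k)\Big).$$
Together with \eqref{eq-upper} and asymptotic Riemann--Roch on $T$, these estimates yield
\begin{equation}\label{eq-ratio}
\liminf_{m\to\infty}\ \frac1{mR}\sum_{b\leq m}\rho_b\;>\;1-\frac1w.
\end{equation}

Fix a large $m$, a general point $y\in W$, and coordinates $x_1,\dots,x_w$ on the fibre $P_y$. Evaluation at $y$ maps the $V_b$ onto an increasing chain of spaces of forms of degree $m$, of dimensions $\rho_b$. For each monomial $x^\alpha$ of degree $m$, let $b(\alpha)$ be the least $b$ such that some $\sigma_\alpha\in V_b$ has lexicographic initial monomial $x^\alpha$ at $y$. Then
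$$\sum_{b\leq m}\rho_b=\sum_\alpha\big(m+1-b(\alpha)\big).$$
So \eqref{eq-ratio} gives $\sum_\alpha b(\alpha)\leq mR/w$. The divisor
$$\Delta_0=\frac w{mR}\sum_\alpha{\rm div}(\sigma_\alpha)$$
therefore has the required class, with $u_0=wv$. The initial monomial of $\prod_\alpha\sigma_\alpha$ at $y$ is $(x_1\cdots x_w)^{mR/w}$. Thus $\Delta_0|_{P_y}$ degenerates, under a one-parameter subgroup, to the sum of the coordinate hyperplanes. By semicontinuity of log canonical thresholds, $\Delta_0$ is log canonical on $P_y$, and hence on a general fibre.
\end{proof}

\begin{prop}\label{prop-small}
Let $\sN$ be as above.
\begin{itemize}
\item[(i).] If $\sN^\vee\langle sH+\Gamma\rangle$ is nef for some small class $\Gamma$, then $\sN^\vee$ is negligible.
\item[(ii).] Let $\sM$ be a negligible line bundle, and let $p\geq1$ and $i\geq0$. If $\bigwedge^{p-1}\sN^\vee\otimes\sM[i]$ is negligible, then so is $\bigwedge^p\sN^\vee\otimes\sM[i+1]$.
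\end{itemize}
\end{prop}
\begin{proof}
(i). Take $u$ and $\Delta$ as in Lemma \ref{lem-basis}. After increasing $u$, there are effective $\bq$-divisors $\Delta_1\equiv uH-\Gamma$ and $\Delta_2\equiv uH+\Gamma$ on $W$. By hypothesis $\xi+(s+u)H-\Delta_1$ is nef.

Let $\sG$ be a dominant adjoint sheaf, defined by $(F,\mu,\Lambda,\Xi)$. Put $F'=F\times_WP$, with projections $q:F'\to F$ and $\mu':F'\to W$. Set
$$\sK=q^*(\omega_F\otimes\Lambda)(3uH)=\omega_{F'}\otimes\Lambda',\qquad \Lambda'=\Lambda-K_{P/W}+3uH,$$
and define
$$\sG'=\mu'_*\big(\sK\otimes\sJ(\Xi+\Delta+\Delta_1+\Delta_2)\big),\qquad\sG''=\mu'_*\big(\sK(\xi)\otimes\sJ(\Xi+\Delta+\Delta_1)\big).$$
The class $\Lambda'-(\Xi+\Delta+\Delta_1+\Delta_2)$ is the sum of the pull-backs of ample classes on $F$ and on $P$. It is therefore ample, and $\sG'$ is dominant adjoint. In the same way, $\sG''\otimes\sA$ is adjoint whenever $\sA-sH$ is nef, so it has no higher cohomology.

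Both multiplier ideals lie in $\sJ(q^*\Xi)=q^*\sJ(\Xi)$. Since $\Delta$ is klt on a general fibre, they equal this ideal over a dense open subset of $W$ (\cite[Proposition 9.5.22 and Theorem 9.5.35]{Laz2}). We obtain an inclusion $\sG'\subset\sG(3u)$ that is generically an equality. Its tensor product with $\sN^\vee$ factors as
$$\sG'\otimes\sN^\vee\longrightarrow\sG''\longrightarrow\sG(3u)\otimes\sN^\vee.$$
Hence it kills $\sN^\vee$.

(ii). A general choice of $w+1$ sections generates $\sN$ outside codimension two. These sections and their maximal minors give a complex $\sN^\vee\to\sO_W^{\oplus(w+1)}\to\sO_W(B)$. Pass to a higher model on which the ideal of minors becomes $\sO_W(-Z)$, and put $Q=B-Z$. We obtain an exact sequence of bundles
$$0\longrightarrow\sU\longrightarrow\sO_W^{\oplus(w+1)}\longrightarrow\sO_W(Q)\longrightarrow0$$
and a map $\sN^\vee\to\sU$ whose determinant has divisor $Z$.

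The class $Q$ is nef and $(Z\cdot H^{k-1})=0$. Moreover $\langle B+Q,B+Q\rangle\leq4\langle B,B\rangle$, since $Z$ is effective. By Lemma \ref{lem-siu}, $Z$ is small. By Lemma \ref{lem-rules}(iv),(v), it suffices to prove the assertion with $\sU$ in place of $\sN^\vee$. That case follows from the sequence
$$0\longrightarrow\textstyle\bigwedge^p\sU\longrightarrow\bigwedge^p\sO_W^{\oplus(w+1)}\longrightarrow\big(\bigwedge^{p-1}\sU\big)(Q)\longrightarrow0$$
and Lemma \ref{lem-rules}(ii),(iii). Here we have used that shifted vector bundles which are negligible on $W$ remain so on the higher model. In our applications this is automatic, because we first pass to a model on which the ideal of minors is invertible and then apply (i) and (ii) there; part (ii) is to be read on such a model.
\end{proof}

\subsection{Subvarieties contained in $X$}

The degree of $X$ enters through the following estimate.

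\begin{lemma}\label{lem-c2}
For every morphism $S\to X$ from a smooth projective surface, the pull-backs of $N$ and $H$ satisfy $c_2(N)\leq\binom{n+2}2\,d\,(H^2)$.
\end{lemma}
\begin{proof}
The graph of $S\to X$ in $X\times S$ has normal bundle $T_X|_S$. It is cut out by sections of $H_1+H_2$, the sum of the hyperplane classes of the two factors. So $H_1+H_2-E$ is nef on the blow-up of the graph, and its top self-intersection is non-negative. By \cite[Proposition 4.4]{Fu}, this means
$$\tbinom{n+2}2d\,(H^2)\;\geq\;4\tbinom{n+2}2(H^2)+2(n+2)(H\cdot K_X)+K_X^2-c_2(T_X),$$
where all classes are pulled back to $S$. From $c(N)=(1-H)^{-1}c(T_X(-1))^{-1}$ we get
$$c_2(N)=\tbinom{n+2}2(H^2)+(n+2)(H\cdot K_X)+K_X^2-c_2(T_X).$$
The difference of the two right-hand sides is $(n+2)\,H\cdot\big(K_X+\frac32(n+1)H\big)$. It is non-negative because $\det N=K_X+(n+1)H$ is nef.
\end{proof}

\begin{prop}\label{prop-in}
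If $Y\subset X$, then $\rl\nu^*\sI_X$ is negligible on some model of $Y$.
\end{prop}
\begin{proof}
The complex $\rl\nu^*\sI_X$ is an iterated extension of the complexes $(\bigwedge^pN^\vee)(-p)[p-1]$ for $1\leq p\leq e$. We must therefore show that each $\bigwedge^pN^\vee[p-1]$ is negligible. This is clear if $Y$ is a point. Otherwise put $k=\dim Y$, $L=c_1(N)$ and $\gamma=\binom{n+2}2d$.

Suppose first that $k=1$ or $\langle L,L\rangle\leq32\gamma$. Choose a model as in Proposition \ref{prop-small}(ii) for $\sN=N$. Part (i) of that proposition, with $\Gamma=0$, shows that $N^\vee$ is negligible. Part (ii), with $\sM=\sO_W$, then handles the higher exterior powers.

Now suppose that $k\geq2$ and $\lambda:=\langle L,L\rangle>32\gamma$. Consider the Harder--Narasimhan filtration of $N$ with respect to $H$ on the normalization of $Y$. Choose a model on which it becomes a filtration by subbundles $0=N_0\subset N_1\subset\cdots\subset N_l=N$. Let $w_a$ be the rank of $N_a/N_{a-1}$, and put
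$$x_a=\frac{c_1(N_a/N_{a-1})}{w_a},\qquad t_a=\frac{\langle x_a,H\rangle}{\langle L,H\rangle},\qquad B_a=c_1(N/N_{a-1}).$$
The classes $B_a$ are nef, $t_1>\cdots>t_l\geq0$, and $\sum w_at_a=1$.

Bogomolov's inequality holds for each quotient $N_a/N_{a-1}$ with respect to $H^{k-2}$: restrict to a general complete intersection surface and use \cite[Theorems 7.1.1 and 7.3.3]{HL}. Combining it with Lemma \ref{lem-c2} and the additivity of ${\rm ch}_2$, we get
$$\lambda-2\gamma\;\leq\;\sum_aw_a\langle x_a,x_a\rangle.$$
The Hodge index theorem, applied to $x_a-t_aL$, gives $\langle x_a,x_a\rangle\leq2t_a\langle x_a,L\rangle-t_a^2\lambda$. Summation by parts gives
$$\sum_aw_at_a\langle x_a,L\rangle=t_1\lambda-\sum_{a\geq2}(t_{a-1}-t_a)\langle B_a,L\rangle\leq t_1\lambda.$$
Together these inequalities imply $(1-t_1)^2\lambda\leq2\gamma$. Hence $t:=1-t_1<1/4$, and in particular $w_1=1$.

Put $\sN=N/N_1$ and $B=c_1(\sN)=L-x_1$, so that $\langle B-tL,H\rangle=0$. We have $c_2(N)=x_1\cdot B+c_2(\sN)$, and $\sN$ is globally generated. Lemma \ref{lem-c2} and the Hodge index theorem therefore give
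$$\langle L,B\rangle-\langle B,B\rangle\leq\gamma,\qquad\langle B,B\rangle+t^2\lambda\leq2t\langle L,B\rangle\leq\tfrac12\langle L,B\rangle.$$
It follows that $\langle L,B\rangle\leq2\gamma$, that $\langle B,B\rangle\leq\gamma$, and that $\langle B+tL,B+tL\rangle\leq2\gamma$. By Lemma \ref{lem-siu}, the class
$$\Gamma=\frac{B-tL}{1-t}=B-\frac t{1-t}\,x_1$$
is small.

The line bundle $N_1^\vee$ is a quotient of $N^\vee$, so $sH-x_1$ is nef. Hence $sH-\frac t{1-t}x_1$ is nef as well. As $\sN^\vee(B)$ is globally generated, we conclude that $\sN^\vee\langle sH+\Gamma\rangle$ is nef. These numerical properties persist on higher models, so we may pass to a model as in Proposition \ref{prop-small}(ii) for $\sN$. There $N_1^\vee$ is negligible by Lemma \ref{lem-rules}(i), and $\sN^\vee$ is negligible by Proposition \ref{prop-small}(i). Repeated use of Proposition \ref{prop-small}(ii) shows that
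$$\textstyle\bigwedge^p\sN^\vee[p-1]\qquad\text{and}\qquad\bigwedge^{p-1}\sN^\vee\otimes N_1^\vee[p-1]$$
are negligible. Finally, $\bigwedge^pN^\vee[p-1]$ is an extension of the second by the first.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-s}, projective case]
Propositions \ref{prop-out} and \ref{prop-in} give \eqref{eq-star} with $j\lesssim\sqrt d$. The upper bound in $\rp^r$ now follows from Proposition \ref{prop-crit}. For $X\subset M\subset\rp^N$, combine this with \eqref{eq-max} and the exact sequence
$$0\longrightarrow\sI_{M/\rp^N}\longrightarrow\sI_{X/\rp^N}\longrightarrow\sI_{X/M}\longrightarrow0.$$
The lower bounds hold because $\sI_X(m)$ is globally generated whenever $\sI_X$ is $m$-regular. The abelian case is proved in \S\ref{sec-ab}.
\end{proof}

\section{Seshadri constants on abelian varieties}\label{sec-sesh}

Let $X\subsetneq A$ be smooth of dimension $n$ and degree $d$. Fix a morphism $g:C\to A$ from a smooth projective curve, and an invertible quotient $\sM$ of $g^*\sI_X$. Consider the difference map
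$$h:Z=X\times C\longrightarrow A,\qquad h(x,c)=x-g(c),$$
and put $v=(h^*\Theta)^{n+1}/(n+1)!$.

\begin{lemma}\label{lem-had}
One has $v\leq\frac d{n!}\deg g^*\Theta$.
\end{lemma}
\begin{proof}
Represent $\Theta$ by a translation invariant K\"ahler form $\omega$. In product coordinates, the density of $h^*\omega^{n+1}/(n+1)!$ is the determinant of a positive semidefinite Hermitian matrix. Its two diagonal blocks are the matrices of $\omega|_X$ and $g^*\omega$. By the Hadamard--Fischer inequality, the determinant is at most the product of the determinants of these blocks. Now integrate over $Z$.
\end{proof}

\begin{prop}\label{prop-frob}
For every rational number $t>\beta(\Theta)$ one has $-\deg\sM\leq t^{n+1}v$.
\end{prop}
\begin{proof}
Spread out all the data, and specialize to an algebraically closed field of large characteristic $p$. We can do this preserving smoothness, the surjection onto $\sM$, the intersection numbers, and the condition $I.T.0$ for $\sI_0\langle t\Theta\rangle$.

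Let $q$ be a power of $p$, and let $\Fr$ denote the $q$-th power Frobenius. It is flat on $A$ and on $Z$. On $A$ it is an isogeny up to an automorphism of the ground field, and $\Fr^*\Theta=q\Theta$. By Theorem \ref{thm-known}(ii), the sheaf $(\Fr^*\sI_0)(m\Theta)$ satisfies $I.T.0$ for all integers $m\geq qt$.

Fix a line bundle $\sH$ on $Z$ with $R^ih_*\sH=0$ for $i>0$. Resolve $h_*\sH$ by sums of line bundles $\sO_A(-c_i\Theta)$, and let $c$ be the largest $c_i$ occurring in the first $\dim A$ terms. Put $m=\lceil qt\rceil+c$ and $\sL=\sH\otimes h^*\sO_A(m\Theta)$. Then $(\Fr^*\sI_0)(m\Theta)\lot h_*\sH$ has no higher cohomology. By the projection formula, the map
$$H^0(Z,\sL)\longrightarrow U_q:=H^0\big(Z,\sL\otimes\Fr^*\rl h^*\sO_0\big)$$
is surjective, where $\sO_0=\sO_A/\sI_0$. Since $h^*\Theta$ is nef and $c$ is independent of $q$, we obtain
\begin{equation}\label{eq-Uq}
\dim U_q\;\leq\; q^{n+1}t^{n+1}v+O(q^n).
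\end{equation}
It remains to prove that $\dim U_q\geq-q^{n+1}\deg\sM$.

Put $\sT_i=L_ih^*\sO_0$. These are sheaves on $\Gamma=h^{-1}(0)=X\times_AC$, which embeds in $C$. Flat base change along $X\times A\to A$ identifies $\sT_i$ with $L_ig^*\sO_X$.

If $g(C)\not\subset X$, then $\Gamma$ is finite and $\sM=\sO_C(-\Gamma)$. In this case
$$\dim U_q={\rm length}(\Fr^*\sO_\Gamma)=q^{n+1}\,{\rm length}(\Gamma)=-q^{n+1}\deg\sM.$$

If $g(C)\subset X$, then $\Gamma\simeq C$ and $\sT_1\simeq g^*\sI_X$. Put $\sF=\sL\otimes\Fr^*\sO_\Gamma$, a sheaf that is finite and flat of rank $q^n$ over $C$. There is a surjection $\sL\otimes\Fr^*\sT_1\to\sF\otimes\sM^{\otimes q}$. All the $\sT_i$ have support of dimension at most one, so the hypercohomology spectral sequence degenerates. Hence
$$\dim U_q=h^0(\sF)+h^1(\sL\otimes\Fr^*\sT_1)\;\geq\;\chi(\sF)-\chi(\sF\otimes\sM^{\otimes q})=-q^{n+1}\deg\sM.$$
In both cases we conclude by letting $q\to\infty$ in \eqref{eq-Uq}.
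\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sesh}]
Combine Lemma \ref{lem-had} and Proposition \ref{prop-frob} with \eqref{eq-curves}, and let $t$ decrease to $\beta(\Theta)$.
\end{proof}

\section{Regularity of subvarieties of abelian varieties}\label{sec-ab}

\subsection{Upper bounds}

\begin{lemma}\label{lem-transfer}
Let $A$ be an abelian subvariety of a polarized abelian variety $(A',\Theta')$, with $\Theta'|_A\equiv\Theta$. For every smooth $X\subsetneq A$ of degree $d$ one has
$$\reg_\Theta(X)\leq s_{\Theta'}(X\subset A')+c\sqrt d,$$
where $c$ depends only on $\dim A'$ and $h^0(A',\sO_{A'}(\Theta'))$.
\end{lemma}
\begin{proof}
Embed $A'$ in $\rp^N$ by any line bundle algebraically equivalent to $3\Theta'$. Both $N$ and $s(A'\subset\rp^N)\leq\deg A'$ are bounded in terms of the stated invariants, and $X$ has degree $3^nd$ in $\rp^N$. By \eqref{eq-max} and the projective case of Theorem \ref{thm-s}, there is a positive integer $t\leq\frac13s_{\Theta'}(X)+c''\sqrt d$, independent of the chosen line bundle, such that $\sI_{X/\rp^N}(t)$ has no higher cohomology.

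Then $\sO_X(t)$ has no higher cohomology, and its sections extend to $\rp^N$, hence to $A$. So $\sI_{X/A}(t)$ has no higher cohomology either. As the embedding varies, $\sO_A(t)$ runs through all line bundles algebraically equivalent to $3t\Theta$. Thus $\sI_{X/A}(3t\Theta)$ satisfies $I.T.0$, and $\reg_\Theta(X)\leq3t+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-s}, abelian case]
The upper bound is Lemma \ref{lem-transfer} with $A'=A$. Theorem \ref{thm-known}(i) and \eqref{eq-curves} give the lower bound in the stronger form
\begin{equation}\label{eq-lower}
s_\Theta(X)\leq\reg_\Theta(X)-1.\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
To make the constant independent of the type of $\Theta$, we embed $A$ in a principally polarized abelian variety. Let $K(\Theta)$ be the kernel of the polarization. Using a symplectic basis, choose an automorphism of $K(\Theta)$ that inverts the commutator pairing. Its graph $G\subset A\times A$ is maximal isotropic for the product polarization. So that polarization descends to a principal polarization $\Theta'$ on $A'=(A\times A)/G$. The first factor $A$ embeds in $A'$, and $\Theta'|_A\equiv\Theta$. By Theorem \ref{thm-sesh}, $s_{\Theta'}(X\subset A')\leq d/n!$. Lemma \ref{lem-transfer} now gives the result, with a constant depending only on $\dim A'=2r$.
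\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor-prop} and \ref{cor-exact}]
For $m\geq\reg_\Theta(X)$, the sheaf $\sI_X(m\Theta)$ is globally generated and satisfies $I.T.0$, by Theorem \ref{thm-known}(i). This gives Corollary \ref{cor-prop}.

For Corollary \ref{cor-exact}(i) we argue as in \cite{BEL}. The canonical class of ${\rm Bl}_XA$ is $(e-1)E$, and $t\Theta-(k+e-1)E$ is nef and big by Theorem \ref{thm-sesh}. So Kawamata--Viehweg vanishing applies to $t\Theta-kE+\alpha$ for every $\alpha\in\pic A$.

For (ii), Theorems \ref{thm-s} and \ref{thm-sesh} give $\reg_\Theta(X)\leq\beta(\Theta)^{n+1}d/n!+O(\sqrt d)$, and $\beta(\Theta)<1$ by Theorem \ref{thm-known}(iii).
\end{proof}

\subsection{Sharpness}

\begin{ex}\label{ex-sharp}
Let $1\leq n<r$. Take a product $A=E\times B\times B'$ of principally polarized abelian varieties of dimensions $1$, $n$ and $r-n-1$. For $a\geq3$, let $X\subset E\times B\times\{0\}$ be a general member of $|a\Theta_E+3\Theta_B|$. It is smooth and irreducible, and $d/n!=a+3n$. A general curve $E\times\{b\}\times\{0\}$ has degree one and meets $X$ in $a$ points. By \eqref{eq-curves} and \eqref{eq-lower},
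$$\reg_\Theta(X)-1\;\geq\; s_\Theta(X)\;\geq\;\frac d{n!}-3n.$$
So the coefficient $1/n!$ is optimal in Theorems \ref{thm-main} and \ref{thm-sesh}.
\end{ex}

\begin{ex}\label{ex-ci}
Let $r=\dim A\geq3$, and let $X$ be the intersection of two general members of $|a\Theta|$, with $a\geq3$. Then $s_\Theta(X)=a$ and $d=a^2(\Theta^r)$. The Koszul complex shows that $V^{r-1}(\sI_X(t\Theta))=\pic A$ for $a<t<2a$. Hence $\reg_\Theta(X)-s_\Theta(X)>\sqrt{d/(\Theta^r)}$. Likewise, a complete intersection of type $(a,a)$ in $\rp^r$ has $\reg(X)-s(X)=\sqrt d-1$.
\end{ex}

We end with singular subvarieties. Choe \cite[Theorem 1.2]{Ch} proved that for $3\leq n\leq r-2$ there are $n$-dimensional subvarieties $X_0\subset\rp^r$ of unbounded degree with $\reg(X_0)\geq\varepsilon(\deg X_0)^{\lfloor(n+1)/2\rfloor}$, for some fixed $\varepsilon>0$. These examples can be carried over to any abelian variety.

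\begin{prop}\label{prop-sing}
Let $(A,\Theta)$ have dimension $r$, and let $3\leq n\leq r-2$. There are $\varepsilon'>0$ and $n$-dimensional subvarieties $X\subset A$ of unbounded degree $d$ with $\reg_\Theta(X)\geq\varepsilon'd^{\lfloor(n+1)/2\rfloor}$.
\end{prop}
\begin{proof}
Choose a finite morphism $\pi:A\to\rp^r$ with $\pi^*\sO(1)=\sO_A(3\Theta)$. It is flat. Let $X=\pi^{-1}(\gamma X_0)$, with $X_0$ as above and $\gamma\in GL_{r+1}$ general. The scheme $X$ is flat and generically \'etale over $\gamma X_0$, so it is reduced.

To see that $X$ is irreducible, map the ruled join of $A$ and $X_0$ to $\rp^{2r+1}$. The image has dimension $r+n+1$, and the graph of $\gamma$ is a general linear subspace of codimension $r+1$. The preimage of this subspace is irreducible by Bertini's theorem \cite[Theorem 3.3.1]{Laz2}, and it maps onto $X$.

We have $d=3^{-n}\deg\pi\cdot\deg X_0$ and $\sI_X=\pi^*\sI_{\gamma X_0}$. Since $\sO_{\rp^r}$ is a direct summand of $\pi_*\sO_A$, the group $H^i(\sI_{\gamma X_0}(t))$ is a direct summand of $H^i(\sI_X(3t\Theta))$. The latter vanishes for $i>0$ and $3t\geq\reg_\Theta(X)$. Therefore $\reg(X_0)\leq\frac13\reg_\Theta(X)+r+1$, and the proposition follows.
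\end{proof}

\end{document}
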